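# Generic growth of Sobolev norms and instability of the KAM tori for the resonant non-linear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for the cubic NLS on $\mathbb T^d$, $d\ge3$, $d\ne4$, the global bounded solutions form a meagre subset of the critical Sobolev space. For $d\ge5$ this norm is stronger than the energy. For all $d\ge 3$ we also prove that linearly stable KAM tori are strongly unstable in an interval of subcritical spaces, which lie above the energy when $d\ge4$. The main tools are an embedding of the toy model of [CKSTT] in the continuous resonant equation and a decoupling estimate valid on an arbitrary smooth background.

## 1. Introduction

This paper concerns the stability, for all times, of the solutions of the completely resonant cubic NLS

$$iu_t+\Delta u=\kappa|u|^2u,\qquad x\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d,\quad \kappa=\pm1. \tag{1}$$

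We take $d\ge3$, write $\|\cdot\|_s$ for the norm of $H^s(\mathbb T^d)$, and set

$$\sigma:=\frac d2-1 .$$

This is the scaling exponent, and the Cauchy problem is locally well posed in $H^\sigma$.

KAM theory provides many solutions of NLS equations which stay bounded forever. We refer to [KP] for dimension one and to [B98], [EK], [GXY], [W] for higher dimension. Infinite dimensional tori on the circle are constructed in [BGR], [BP]. For equation (1), in any dimension, M. Procesi and C. Procesi [PP] obtained reducible tori with any number of frequencies, among them families of linearly stable ones. Two questions remain. Are these tori stable for the non-linear flow? Is boundedness the typical behaviour, or is the growth of Sobolev norms, which Bourgain asked about in [B00], typical instead?

Following Hani [H], we call a solution $u$ defined on $[0,\infty)$ *strongly unstable in $H^s$* if for all $\delta,K>0$ there is a smooth solution $v$ on some interval $[0,T]$ with

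$$\|v(0)-u(0)\|_s<\delta,\qquad \|v(T)\|_s>K .$$

Hani observed that, by Baire's theorem, strong instability of sufficiently many solutions makes unbounded orbits generic. To prove strong instability one adds to $u$ a small wave of high frequency $N$ and lets it grow. One then meets two problems:

the *detuning*: a wave of size $\delta$ in $H^s$, carried by finitely many modes, evolves on the time scale $\delta^{-2}N^{2s}$. The solution $u$ shifts the frequencies of these modes by unequal amounts, typically of order $N^{-2}$, and for $s>1$ this destroys the resonances;

the *background*: nothing is known about the dynamics near a general solution on a time scale which diverges with $N$.

The zero solution on $\mathbb T^2$ is strongly unstable for $s>1$ by the work of Colliander, Keel, Staffilani, Takaoka and Tao [CKSTT]; see [GK] for time estimates. Strong instability on $\mathbb T^2$ was proved for $0<s<1$ near plane waves in [H], and near finite gap tori in [GHHMP]. For large $s$, plane waves are instead stable for very long times [FGL]. Unbounded orbits exist on $\mathbb R\times\mathbb T^d$ [HPTV]. Recently Chen [Ch] constructed infinite cascades on $\mathbb T^2$, starting from a one dimensional solution with specially tuned actions. All these results use particular backgrounds. Generic unboundedness is known for the Szegő equation [GG], thanks to its integrability. To our knowledge it was not known for (1) in any space where the equation is well posed.

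We perturb $u$ by a wave concentrated at one point. On the square torus such a wave refocuses periodically, and it evolves on the much shorter time scale $\delta^{-2}N^{2(s-\sigma)}$. Its profile follows the *continuous resonant equation* of [FGH], [BGHS]. Three issues have to be settled.

1. The profile must grow by an arbitrary factor. The toy model of [CKSTT] does not embed directly, because a concentrated wave interacts with itself more strongly than with the other waves. We use the logarithmic effect underlying [HPTV] to make the ratio of the two interactions exactly $3$. With this ratio the toy model reappears after a change of phases.
2. The growth must be transferred to the torus.
3. The wave must decouple from $u$. A qualitative decoupling of this kind appears in [IP]. We need a quantitative one, which we derive from Galilean invariance.

The outcome is the following.

**Theorem 1.** *Let $d\ge3$, $d\neq4$. Every solution of (1) in $H^\sigma$ defined on $[0,\infty)$ is strongly unstable in $H^\sigma$. The initial data whose solution is defined on $[0,\infty)$ and bounded in $H^\sigma$ form a meagre subset of $H^\sigma$.*

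In particular every KAM torus, elliptic or hyperbolic, is strongly unstable. Moreover small data in $H^\sigma$ need not stay small, in contrast with the small data theory on $\mathbb R^d$. The exception $d=4$ is necessary, since then $\sigma=1$ and the defocusing energy controls the norm.

Above the critical exponent we need a mild hypothesis. A smooth solution $u$ on $[0,\infty)$ is *polynomially stable of order $\alpha\geq 0$* if it is bounded in every $H^m$ and the flow $U(t,t')$ of the equation linearized at $u$ satisfies

$$\|U(t,t')\|_{H^\rho\to H^\rho}\le C(1+t-t')^\alpha,\qquad 0\le t'\le t,\quad 0\le\rho\le\sigma .$$

**Theorem 2.** *Let $d\ge3$. A solution which is polynomially stable of order $\alpha$ is strongly unstable in $H^s$ for*

$$\sigma<s<\sigma+\frac1{40d(\alpha+2)} .$$

*This applies, with $\alpha=2$, to the elliptic tori of [PP] (see Section 8).*

No Melnikov condition of higher order and no tuning of the frequencies is required. On $\mathbb T^4$, for instance, these linearly stable tori are strongly unstable for $1<s<1+1/640$. We have not optimized the interval.

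These results have definite limits. They do not cover $d=2$ or large $s$. Genericity is proved only at the critical exponent. Theorem 1 does not decide whether a generic solution blows up in finite time or is global and unbounded.

**The plan of the paper.** There are four parts. Part 1 recalls the results of [CKSTT] and proves growth for the continuous resonant equation. Part 2 constructs the concentrated waves on the torus. Part 3 shows that they decouple from a smooth background. Part 4 verifies polynomial stability for the KAM tori and proves Theorems 1 and 2.

# Part 1. The resonant systems

## 2. Summary of results from [CKSTT]

A *rectangle* is a quadruple $(j_1,j_2,j_3,j)$ in $\mathbb Z^2$ with

$$j_1-j_2+j_3=j,\qquad \Omega:=|j_1|^2-|j_2|^2+|j_3|^2-|j|^2=0 .$$

It is *trivial* if $j_1=j$ or $j_3=j$.

**Proposition 2.1** ([CKSTT], Sections 2–4). *Let $s>0$ and let $p$ be a large integer.*

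*i) There is a finite set $\Lambda=\Lambda_1\sqcup\dots\sqcup\Lambda_p\subset\mathbb Z^2$ with the following properties.*

- *If three vertices of a rectangle lie in $\Lambda$, so does the fourth.*
- *Every non-trivial rectangle in $\Lambda$ has one diagonal in some $\Lambda_k$ and the other in $\Lambda_{k+1}$.*
- *Up to the order of the vertices, a point of $\Lambda_k$ lies in exactly one such rectangle meeting $\Lambda_{k+1}$ (if $k<p$), and in exactly one meeting $\Lambda_{k-1}$ (if $k>1$).*
- *The ratio $\sum_{\Lambda_{p-2}}|j|^{2s}\big/\sum_{\Lambda_3}|j|^{2s}$ is within a factor $2$ of $2^{(s-1)(p-5)}$.*

*ii) For every $\epsilon>0$ the toy model*

$$\dot c_k=-i|c_k|^2c_k+2i\bar c_k(c_{k-1}^2+c_{k+1}^2),\qquad 1\le k\le p,\quad c_0=c_{p+1}=0,\tag{2}$$

*has a solution with $\sum|c_k|^2=1$, $|c_3(0)|\ge1-\epsilon$ and $|c_{p-2}(T_0)|\ge1-\epsilon$ for some $T_0>0$.*

In [CKSTT] the last property in i) is stated for $s>1$. It is computed there on an explicit configuration which $\Lambda$ approximates arbitrarily well up to dilation, so it holds for every $s>0$. The case $s<1$ is used in [H], [GHHMP].

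We need a resonant system in which the self-interaction is tripled:

$$i\dot B_j=\sum_{\text{rectangles }(j_1,j_2,j_3,j)} w\,B_{j_1}\bar B_{j_2}B_{j_3},\qquad w=\begin{cases}3&\text{if } j_1=j_2=j_3,\\ 1&\text{otherwise.}\end{cases}\tag{3}$$

**Lemma 2.2.** *Let $s>0$, $s\ne1$ and $\Gamma>1$. There are a global solution of (3), supported on a finite set, and a time $T_0>0$ such that*

$$\sum|j|^{2s}|B_j(T_0)|^2\ge\Gamma^2\sum|j|^{2s}|B_j(0)|^2>0 .$$

*Proof.* The trivial rectangles contribute $(2\mathcal M+|B_j|^2)B_j$, where $\mathcal M=\sum|B_j|^2$ is conserved. Set $B_j=e^{-2i\mathcal Mt}b_k$ for $j\in\Lambda_k$, and $B_j=0$ outside $\Lambda$. By Proposition 2.1 i), system (3) becomes

$$i\dot b_k=|b_k|^2b_k+2\bar b_k(b_{k-1}^2+b_{k+1}^2).$$

The substitution $b_k=i^kc_k$ turns this into (2).

As $\epsilon\to0$, the sums at times $0$ and $T_0$ tend to $\sum_{\Lambda_3}|j|^{2s}$ and $\sum_{\Lambda_{p-2}}|j|^{2s}$ respectively. For $s>1$ take $p$ large and then $\epsilon$ small. For $s<1$ do the same with the reversed solution $\bar B(T_0-t)$. ∎

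## 3. The continuous resonant equation

Let $\Sigma^m$ be the space of functions on $\mathbb R^d$ such that every product of at most $m$ of the operators $x_i,\partial_i$ sends them into $L^2$. We fix $m=4d$. Fourier transforms on Euclidean spaces are unitary. Set

$$\mathcal T(g)=\int_{\mathbb R}e^{-i\tau\Delta}\big(|e^{i\tau\Delta}g|^2e^{i\tau\Delta}g\big)\,d\tau .$$

**Theorem 3.** *Let $0<s\le d/2$, $s\ne1$, $\Gamma>1$ and $c\in\mathbb R\setminus\{0\}$. The equation $i\dot g=c\,\mathcal T(g)$ has a solution $g\in C^2([0,1],\Sigma^m)$ such that $g(0)$ is a Schwartz function and*

$$\|g(1)\|_{\dot H^s}\ge\Gamma\|g(0)\|_{\dot H^s}>0 .$$

### 3.1. The ansatz

Write $x=(y,z)\in\mathbb R^{d-1}\times\mathbb R$ and regard $\mathbb Z^2$ as a subset of $\mathbb R^{d-1}$. For small $\varepsilon>0$ set

$$R=\varepsilon^{-1/3},\qquad \ell=\log(\varepsilon^{-2/3}),$$

and look for solutions of the form

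$$g(y,z)=\sum_{j\in\mathbb Z^2}e^{iRj\cdot y}\,G_j(\varepsilon y,z).\tag{4}$$

On functions of $(Y,z)$ define

$$A^j_\tau=\exp\big(i\tau\varepsilon^2\Delta_Y-2\tau R\varepsilon\, j\cdot\nabla_Y\big),\qquad E^j_\tau=A^j_\tau\, e^{i\tau\partial_z^2}.$$

For $j=j_1-j_2+j_3$ put

$$I_\tau(F_1,F_2,F_3)=E^j_{-\tau}\Big(E^{j_1}_\tau F_1\;\overline{E^{j_2}_\tau F_2}\;E^{j_3}_\tau F_3\Big).$$

Then $\mathcal T(g)$ is again of the form (4), with components

$$\mathcal T^\varepsilon(G)_j=\sum_{j_1-j_2+j_3=j}\int_{\mathbb R}e^{-i\tau R^2\Omega}\,I_\tau(G_{j_1},G_{j_2},G_{j_3})\,d\tau .$$

**Lemma 3.1.** *For $k\ge2d+2$, uniformly in $0<\varepsilon\le1$ and in $j_1,j_2,j_3$,*

$$\|I_\tau(F_1,F_2,F_3)\|_{\Sigma^k}\le C_k\langle\tau\rangle^{-1}\langle\varepsilon^2\tau\rangle^{1-d}\prod_i\|F_i\|_{\Sigma^k}.$$

*Proof.* We have

$$\|E^j_\tau F\|_\infty\le C\langle\tau\rangle^{-1/2}\langle\varepsilon^2\tau\rangle^{-(d-1)/2}\|F\|_{\Sigma^{d+1}} .$$

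For $|\tau|\le1$ this is the Sobolev embedding. For $1\le|\tau|\le\varepsilon^{-2}$ use the dispersive estimate in $z$, with values in $H^d_Y$. For larger $|\tau|$ use the dispersive estimate in all the variables.

Let $D$ be multiplication by a coordinate. Then $E^j_\tau DE^j_{-\tau}=D+a\cdot j+ib\,\partial$, where $\partial$ is the corresponding derivative and $a,b$ are real and independent of $j$. Since $j=j_1-j_2+j_3$, it follows that

$$DI_\tau(F_1,F_2,F_3)=I_\tau(DF_1,F_2,F_3)-I_\tau(F_1,DF_2,F_3)+I_\tau(F_1,F_2,DF_3).$$

Derivatives satisfy the same rule with three plus signs. When at most $k$ operators are distributed in this way, two of the factors receive at most $k/2$ each. We estimate these two in $L^\infty$ and the remaining one in $L^2$. ∎

Taking $\varepsilon=1$ and $j_i=0$, we see that $\mathcal T$ comes from a bounded trilinear map on $\Sigma^m$. Let $\mathcal Z$ be the Banach space with norm $\sum_j\langle j\rangle^m\|G_j\|_{\Sigma^m}$. By the same lemma, $\ell^{-1}\mathcal T^\varepsilon$ comes from a trilinear map on $\mathcal Z$ which is bounded uniformly for small $\varepsilon$.

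### 3.2. The logarithmic limit

Let $\mathcal F$ be the Fourier transform in $z$, and write $\tilde F=\mathcal FF$.

**Lemma 3.2.** *Fix $j_1,j_2,j_3$ and let $F_1,F_2,F_3$ range in a bounded subset of the Schwartz space. Put $\Pi=\tilde F_1\overline{\tilde F_2}\tilde F_3$. As $\varepsilon\to0$, in $L^2$,*

$$\int_{\mathbb R}e^{-i\tau R^2\Omega}I_\tau\,d\tau=\begin{cases}w\,\ell\;\mathcal F^{-1}\Pi+O(1)&\text{if }\Omega=0,\\ O(1)&\text{if }\Omega\ne0,\end{cases}$$

*with $w$ as in (3).*

*Proof.* By Lemma 3.1, the regions $|\tau|\le1$ and $|\tau|\ge\varepsilon^{-2}$ contribute $O(1)$.

For $|\tau|\ge1$ use the factorization $e^{i\tau\partial_z^2}=M\mathcal D\mathcal FM$. Here $M$ is multiplication by $e^{iz^2/4\tau}$ and $\mathcal Df(z)=(2i\tau)^{-1/2}f(z/2\tau)$. It gives

$$I_\tau=\frac1{2|\tau|}\,M^{-1}\mathcal F^{-1}A^j_{-\tau}\Big(A^{j_1}_\tau\mathcal FMF_1\;\overline{A^{j_2}_\tau\mathcal FMF_2}\;A^{j_3}_\tau\mathcal FMF_3\Big).$$

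The operators $A^j_\tau$ are unitary on the algebra $H^d(\mathbb R^d)$. In this algebra $\mathcal FMF_i=\tilde F_i+O(|\tau|^{-1})$. Moreover $\|(M^{-1}-1)\mathcal F^{-1}f\|_{L^2}\le C|\tau|^{-1}\|f\|_{H^2}$. Hence, in $L^2$,

$$I_\tau=\frac{\mathcal F^{-1}K_\tau}{2|\tau|}+O(\tau^{-2}),\qquad K_\tau=A^j_{-\tau}\Big(A^{j_1}_\tau\tilde F_1\;\overline{A^{j_2}_\tau\tilde F_2}\;A^{j_3}_\tau\tilde F_3\Big).$$

If $j_1=j_2=j_3$ the translations cancel, and $K_\tau=\Pi+O(\varepsilon^2|\tau|)$. In this case set $\tau_*=\varepsilon^{-2}$.

Otherwise set $\tau_*=(R\varepsilon)^{-1}=\varepsilon^{-2/3}$. For $|\tau|\le\tau_*$ we have $K_\tau=\Pi+O(|\tau|/\tau_*)$. For $\tau_*\le|\tau|\le\varepsilon^{-2}$, the three factors are translates of functions which stay in a bounded subset of the Schwartz space. Two of the translation vectors differ by at least $2|\tau|/\tau_*$, so $K_\tau=O(\tau_*/|\tau|)$.

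In both cases the integral equals

$$\Big(\int_{1\le|\tau|\le\tau_*}e^{-i\tau R^2\Omega}\frac{d\tau}{2|\tau|}\Big)\mathcal F^{-1}\Pi+O(1).$$

If $\Omega=0$ the scalar factor is $\log\tau_*=w\ell$. If $\Omega\neq0$ it is bounded, because $R^2|\Omega|\ge1$. ∎

### 3.3. Proof of Theorem 3

Take $B$ from Lemma 2.2, with $2\Gamma$ in place of $\Gamma$. Choose $\chi\in C_c^\infty(\mathbb R^d)$ with $0\le\chi\le1$ and $|\{\chi=1\}|\ge\frac12\int\chi^2>0$. Define

$$\tilde G^0_j(t)=\chi\,B_j(\chi^2t),\qquad 0\le t\le T_0 .$$

Only finitely many components are non-zero, and they stay in a bounded subset of the Schwartz space. The functions $\tilde G^0_j$ solve (3) pointwise.

By Lemma 3.2, the finitely many components of $i\dot G^0-\ell^{-1}\mathcal T^\varepsilon(G^0)$ are $O(\ell^{-1})$ in $L^2$. By Lemma 3.1 they are $O(1)$ in $\Sigma^{2m}$. By interpolation, this error is $O(\ell^{-1/2})$ in $\mathcal Z$.

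We now apply Gronwall's lemma in $\mathcal Z$. For small $\varepsilon$, the solution of

$$i\dot G=\ell^{-1}\mathcal T^\varepsilon(G),\qquad G(0)=G^0(0),$$

exists on $[0,T_0]$ and satisfies $\|G-G^0\|_{\mathcal Z}=O(\ell^{-1/2})$. Formula (4) then gives a solution $g^\varepsilon$ of $i\dot g=\ell^{-1}\mathcal T(g)$ in $\Sigma^m$, with Schwartz initial datum.

The $j$-th term of (4) has $\dot H^s$ norm at most $C\varepsilon^{-(d-1)/2}R^s\langle j\rangle^s\|G_j\|_{H^s}$. The finitely many terms coming from $G^0$ are asymptotically orthogonal. Therefore

$$\lim_{\varepsilon\to0}\varepsilon^{d-1}R^{-2s}\|g^\varepsilon(t)\|_{\dot H^s}^2=\sum_j|j|^{2s}\int\chi^2|B_j(\chi^2t)|^2 .$$

Restricting the integral to $\{\chi=1\}$, we see that the right side at $t=T_0$ is at least $2\Gamma^2$ times its value at $t=0$. Fix $\varepsilon$ small.

For $c>0$ take $g(t)=(T_0/c\ell)^{1/2}g^\varepsilon(T_0t)$. For $c<0$ take the complex conjugate of the solution for $|c|$, using $\mathcal T(\bar g)=\overline{\mathcal T(g)}$. ∎

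# Part 2. Concentrated waves on the torus

## 4. Functional setting

We use the spaces of Herr, Tataru and Tzvetkov [HTT1]. The measure on $\mathbb T^d$ is normalized, and $J$ denotes a time interval of length at most $2\pi$. Let $\|f\|_{V^2}$ be the sum of the supremum norm and the $2$-variation of $f$ on $J$. Set

$$\|z\|_{Y^\rho}^2=\sum_{j\in\mathbb Z^d}\langle j\rangle^{2\rho}\big\|e^{it|j|^2}\hat z(t,j)\big\|_{V^2}^2,\qquad \|F\|_{\mathcal N^\rho}=\sup_{\|\phi\|_{Y^{-\rho}}\le1}\Big|\int_J\!\int F\bar\phi\Big| .$$

We write $P_Q$ for the Fourier projection on a set $Q\subset\mathbb Z^d$. The following facts are known.

**(F1)** ([HTT1]) We have $\|z\|_{L^\infty H^\rho}\lesssim\|z\|_{Y^\rho}$ and $\|F\|_{\mathcal N^\rho}\lesssim\|F\|_{L^1H^\rho}$. If $iz_t+\Delta z=F$ on $J=[t_0,t_1]$, then $\|z\|_{Y^\rho}\lesssim\|z(t_0)\|_\rho+\|F\|_{\mathcal N^\rho}$.

**(F2)** ([BD], [KV]) If $p>2(d+2)/d$ and $Q$ is a cube of side $M\ge 1$, then

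$$\|P_Qz\|_{L^p(J\times\mathbb T^d)}\lesssim M^{\frac d2-\frac{d+2}p}\|P_Qz\|_{Y^0}.$$

**(F3)** ([HTT2], [Wa], [KV], [KK]) Every datum in $H^\sigma$ has a maximal solution, continuous in $H^\sigma$ and locally in $Y^\sigma$. Smooth data give smooth solutions. The data whose solution exists on $[0,T]$ form an open set, on which the solution depends continuously on the datum.

A solution which stays bounded in $Y^\sigma$ up to a finite time has a limit in $H^\sigma$ at that time, since functions of finite $2$-variation have one-sided limits. Hence it can be continued.

Set

$$\nu=\tfrac18,\qquad\sigma'=\sigma-\nu .$$

**Lemma 4.1.** *The following estimates hold, also when some of the factors are conjugated:*

$$\|z_1z_2z_3\|_{\mathcal N^\rho}\lesssim\|z_1\|_{Y^\rho}\|z_2\|_{Y^\sigma}\|z_3\|_{Y^\sigma},\qquad0\le\rho\le\sigma,\tag{5}$$

$$\||z|^2z\|_{\mathcal N^\rho}\lesssim\|z\|_{Y^\rho}\|z\|_{Y^\sigma}^2,\qquad0\le\rho\le\sigma+1,\tag{6}$$

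$$\|z_1z_2z_3\|_{\mathcal N^\sigma}\lesssim\big(\|z_1\|_{Y^\sigma}\|z_2\|_{Y^{\sigma'}}+\|z_1\|_{Y^{\sigma'}}\|z_2\|_{Y^\sigma}\big)\|z_3\|_{Y^{\sigma+\nu}}.\tag{7}$$

*Proof.* Consider four functions with dyadic frequencies $M_1\ge M_2\ge M_3\ge M_4$. The integral of their product vanishes unless $M_1\sim M_2$. Cut the first two into cubes of side $M_3$; each cube of the first interacts with boundedly many cubes of the second.

Apply (F2) with $p=3(d+2)/(d+\frac54)$ to the first three functions, and with exponent $4(d+2)/3$ to the last one. These exponents are admissible for $d\ge3$, and they are Hölder conjugate. We find that the integral is bounded by a constant times

$$M_3^{\sigma-1/4}M_4^{\sigma+1/4}$$

times the product of the four $Y^0$ norms.

Now measure the four functions in $Y^{a_1},\dots,Y^{a_4}$, where $(a_i)$ is any permutation of $(0,0,\sigma-\theta,\sigma+\theta)$ and $|\theta|\le\nu$. Since $\sum a_i=2\sigma$, the resulting weight is comparable to

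$$(M_3/M_1)^{a_1+a_2}\,(M_4/M_3)^{\sigma+1/4-a_4}\le(M_4/M_3)^{1/8}.$$

The dyadic sum converges absolutely, by Cauchy–Schwarz in $M_1\sim M_2$ and Schur's test in $M_3,M_4$.

Let $N_i$ be the frequency of $z_i$ and $N_0$ that of the test function. In the region where $N_i$ is the largest of $N_1,N_2,N_3$ we have $N_0^\rho\lesssim N_i^\rho$. So this region contributes at most

$$C\|z_i\|_{Y^\rho}\|z_k\|_{Y^{\sigma-\theta}}\|z_l\|_{Y^{\sigma+\theta}},\qquad\{i,k,l\}=\{1,2,3\}.$$

In the same region any positive power of $N_k$ or $N_l$ may be moved onto $N_i$. Taking $\theta=0$ gives (5) and (6), and taking $\theta=\nu$ gives (7). ∎

## 5. The concentrated waves

For $g\in\Sigma^m$ and $N\ge1$ define

$$S_Ng=N^{1-d}\sum_{j\in\mathbb Z^d}\hat g(j/N)\,e^{ij\cdot x}.$$

We have $|\hat g|+|\nabla\hat g|\lesssim\langle\xi\rangle^{-2d}\|g\|_{\Sigma^m}$. Hence, for $0\le\rho\le\sigma+1$ and $a\in\mathbb Z^d$ with $|a|\le N$,

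$$\|S_Ng\|_\rho\lesssim N^{\rho-\sigma}\|g\|_{\Sigma^m},\qquad\|(e^{ia\cdot x}-1)S_Ng\|_0\lesssim|a|N^{-1-\sigma}\|g\|_{\Sigma^m}.\tag{8}$$

By convergence of Riemann sums, for $0<s\le\sigma+1$,

$$N^{\sigma-s}\|S_Ng\|_s\to\|g\|_{\dot H^s}\qquad(N\to\infty).\tag{9}$$

### 5.1. The resonant sum

Let

$$\mathcal T_{\rm per}(f)=\int_0^{2\pi}e^{-i\tau\Delta}\big(|e^{i\tau\Delta}f|^2e^{i\tau\Delta}f\big)\,d\tau .$$

By (F1) and (5), it comes from a bounded trilinear map on $H^\sigma$.

We use the classical asymptotics for the zeros of the quadratic form $a\cdot b$ in $2d\ge6$ variables ([HB], Theorem 5; see also [BGHS]). There is $c_d>0$ such that, for $F\in C_c(\mathbb R^{2d})$,

$$N^{2-2d}\sum_{a,b\in\mathbb Z^d,\ a\cdot b=0}F(a/N,b/N)\longrightarrow c_d\int F(\xi_1,\xi_2)\,\delta(\xi_1\cdot\xi_2)\,d\xi_1\,d\xi_2 .\tag{10}$$

Since these are positive measures, the convergence is uniform on bounded equicontinuous families with a common compact support.

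**Lemma 5.1.** *There is $c_*>0$ such that $\|\mathcal T_{\rm per}(S_Ng)-c_*S_N\mathcal T(g)\|_\sigma\to0$ as $N\to\infty$, uniformly for $g$ in compact subsets of $\Sigma^m$.*

*Proof.* Both terms are Lipschitz in $g$ on bounded sets, uniformly in $N$. So it suffices to treat a single $g$ with $\hat g\in C_c^\infty$. Put

$$F_\xi(\xi_1,\xi_2)=\hat g(\xi+\xi_1)\,\overline{\hat g(\xi+\xi_1+\xi_2)}\,\hat g(\xi+\xi_2).$$

This vanishes identically for large $|\xi|$. The $j$-th Fourier coefficient of $\mathcal T_{\rm per}(S_Ng)$ is

$$2\pi N^{3-3d}\sum_{a\cdot b=0}F_{j/N}(a/N,b/N).$$

On the other hand, $\widehat{\mathcal T(g)}(\xi)$ is a fixed positive multiple of $\int F_\xi\,\delta(\xi_1\cdot\xi_2)$. By (10), for the appropriate $c_*$, the Fourier coefficients of the difference are $o(N^{1-d})$ uniformly in $j$. They vanish for $|j|\ge CN$. Since $2-2d+2\sigma+d=0$, the $H^\sigma$ norm tends to zero. ∎

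### 5.2. The exact solutions

From now on $g$ is a solution given by Theorem 3 with $c=\kappa c_*$. Constants denoted by $C_0$ depend only on $d$ and $g$. Given integers $n$ and $N$, set

$$\eta=n^{-1/2},\qquad T=2\pi n,$$

and let $W$ be the smooth solution of (1) with $W(0)=\eta S_Ng(0)$.

**Proposition 5.2.** *If $n$ and $N$ exceed a constant depending on $d$ and $g$, then $W$ exists on $[0,T]$ and has the following properties, on every $J\subset[0,T]$.*

*i) $\|W(T)-\eta S_Ng(1)\|_\sigma\le C_0\eta(\eta^2+\epsilon_N)$, where $\epsilon_N\to0$ does not depend on $n$.*

*ii) $\|W\|_{Y^\rho}\le C_0\eta N^{\rho-\sigma}$ for $0\le\rho\le\sigma+1$.*

*iii) If $Q=\{j:|k\cdot j-b|\le N^{2/5}\}$, with $k\in\mathbb Z^d\setminus\{0\}$ and $b\in\mathbb R$, then $\|P_QW\|_{Y^0}\le C_0\eta N^{-\sigma-1/5}$.*

*Proof.* i) By (F1) and (5), a datum $f$ which is small in $H^\sigma$ has a solution on $[0,2\pi]$. This solution equals $e^{it\Delta}f+O(\|f\|_\sigma^3)$ in $Y^\sigma$. Since $e^{2\pi i\Delta}$ is the identity, its value at time $2\pi$ is

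$$f-i\kappa\mathcal T_{\rm per}(f)+O(\|f\|_\sigma^5).$$

Put $f_l=\eta S_Ng(l/n)$. By Taylor's formula and Lemma 5.1,

$$f_{l+1}=f_l-i\kappa\mathcal T_{\rm per}(f_l)+O(\eta^5+\eta^3\epsilon_N)\quad\text{in }H^\sigma .$$

Hence $d_l=\|W(2\pi l)-f_l\|_\sigma$ satisfies, as long as $d_l\le\eta$,

$$d_{l+1}\le(1+C_0\eta^2)d_l+C_0\eta^3(\eta^2+\epsilon_N).$$

Since $d_0=0$ and $n\eta^2=1$, induction gives $d_l\le C_0\eta(\eta^2+\epsilon_N)\le\eta$ for $l\le n$. This proves existence and i). It also gives $\|W\|_{Y^\sigma}\le C_0\eta$.

ii) By (6) and (F1), on each period the $Y^\rho$ norm of $W$ is bounded by a constant times its initial $H^\rho$ norm. The $H^\rho$ norm therefore grows by a factor at most $1+C_0\eta^2$ in each period. There are $n=\eta^{-2}$ periods, so ii) follows from (8).

iii) For $a\in\mathbb Z^d$, the function

$$W^a(t,x)=e^{i(a\cdot x-|a|^2t)}W(t,x-2at)$$

solves (1). The sequence $e^{it|j|^2}\widehat{W^a}(t,j)$ is the translate by $a$ of the corresponding sequence for $W$. If $|a|\le N$, then ii) gives $\|W^a\|_{Y^\sigma}\le C_0\eta$. We repeat the argument of ii) for the difference $W^a-W$, using (5) with $\rho=0$ and (8). This yields

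$$\|W^a-W\|_{Y^0}\le C_0\eta|a|N^{-1-\sigma}.$$

Let $L=\lceil N^{2/5}\rceil$ and choose a coordinate vector $e_i$ with $k_i\ne0$. The sets $Q+a$, for $a=l(2L+1)e_i$ with $1\le l\le L$, are disjoint. For one of them, $\|P_{Q+a}W\|_{Y^0}\le L^{-1/2}\|W\|_{Y^0}$. For this $a$,

$$\|P_QW\|_{Y^0}=\|P_{Q+a}W^a\|_{Y^0}\le C_0\eta N^{-\sigma}\big(L^{-1/2}+L^2N^{-1}\big)\le C_0\eta N^{-\sigma-1/5}.\qquad∎$$

# Part 3. The interaction with a background

In this part $u$ is a smooth solution of (1) on $[0,T]$ with $\sup_t\|u(t)\|_{10d}\le\mathsf B$. Constants denoted by $C$ may depend on $d$, $g$ and $\mathsf B$, but not on $n$ or $N$. We recall that $C_0$ does not depend on $u$. Let $\mu=\int|u|^2$, which is conserved.

## 6. The linearized equation

Set

$$L_u\zeta=\kappa(2|u|^2\zeta+u^2\bar\zeta),$$

and let $U(t,t')$ be the flow of $i\zeta_t+\Delta\zeta=L_u\zeta$.

**Lemma 6.1.** *There is $h=h(d,\mathsf B)\in(0,1]$ such that the following holds on every $J=[t_0,t_1]\subset[0,T]$ of length at most $h$. If $i\zeta_t+\Delta\zeta=L_u\zeta+F$ and $\rho\in\{\sigma,\sigma'\}$, then*

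$$\|\zeta\|_{Y^\rho}\le C_0\big(\|\zeta(t_0)\|_\rho+\|F\|_{\mathcal N^\rho}\big),\qquad\|\zeta(t_1)-U(t_1,t_0)\zeta(t_0)\|_\rho\le C_0\|F\|_{\mathcal N^\rho}.\tag{11}$$

*Moreover*

$$\|U(t_1,t_0)f\|_\sigma\le\|f\|_\sigma+C\|f\|_{\sigma'}.\tag{12}$$

*Proof.* We have $\|L_u\zeta\|_{\mathcal N^\rho}\le Ch\|\zeta\|_{Y^\rho}$. For small $h$ this term is absorbed in (F1), which gives the first bound in (11). The second is the first one applied to $\zeta-U(\cdot,t_0)\zeta(t_0)$.

For (12), let $\zeta=U(\cdot,t_0)f$ and $\psi=\langle D\rangle^{\sigma-1}\zeta$. The commutator of $\langle D\rangle^\rho$ with multiplication by $u^2$ or $|u|^2$ has order $\rho-1$. Since $|u|^2$ is real,

$$\frac d{dt}\|\zeta\|_\sigma^2=2\kappa\,\mathrm{Im}\int u^2\big(\overline{\langle D\rangle^\sigma\zeta}\big)^2+O(\|\zeta\|_\sigma\|\zeta\|_{\sigma-1}).$$

Let $q=\kappa\,\mathrm{Re}\int u^2\bar\psi^2$, so that $|q|\le C\|\zeta\|_{\sigma-1}^2$. We have $\bar\psi_t=-i\Delta\bar\psi+O(\|\zeta\|_{\sigma-1})$ in $L^2$, and $\Delta=1-\langle D\rangle^2$. Therefore

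$$\dot q=-2\kappa\,\mathrm{Im}\int u^2\big(\overline{\langle D\rangle^\sigma\zeta}\big)^2+O(\|\zeta\|_\sigma\|\zeta\|_{\sigma-1}).$$

We add the two identities and integrate over $J$. On $J$ the norms of $\zeta$ in $H^\sigma$ and $H^{\sigma-1}$ are at most $C$ times the corresponding norms of $f$. Hence

$$\|\zeta(t_1)\|_\sigma^2\le\|f\|_\sigma^2+C\|f\|_\sigma\|f\|_{\sigma-1},$$

which implies (12). ∎

We decrease $h$ so that $2\mu h\le1$.

## 7. Decoupling

Set

$$Z=e^{-2i\kappa\mu t}W,\qquad\gamma=\frac1{20d}.$$

On intervals of length at most $h$, the bounds ii) and iii) of Proposition 5.2 hold for $Z$ as well, with constants $C_0$.

Let $v$ be the solution of (1) with $v(0)=u(0)+W(0)$, and put $e=v-u-Z$. Then $e(0)=0$ and

$$ie_t+\Delta e=L_ue+\kappa(\mathcal S_1+\mathcal S_2+\mathcal R),$$

where

$$\mathcal S_1=2(|u|^2-\mu)Z+u^2\bar Z,\qquad \mathcal S_2=2u|Z|^2+\bar uZ^2 .$$

The remainder $\mathcal R$ is a sum of monomials of the types $ZZe$, $uZe$, $uee$, $Zee$, $eee$, with possible conjugations.

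### 7.1. The source terms

**Lemma 7.1.** *On every interval $J$ of length at most $h$ we have $\|\mathcal S_1+\mathcal S_2\|_{\mathcal N^\sigma}\le CN^{-4\gamma}$.*

*Proof.* By (F1), $\|u\|_{Y^{\sigma+\nu}}\le C$. So (7) gives $\|\mathcal S_2\|_{\mathcal N^\sigma}\le CN^{-\nu}$, and $\nu\ge4\gamma$.

For $\mathcal S_1$ we use the inequality

$$\Big|\int_Je^{i\omega t}f(t)\,dt\Big|\lesssim\langle\omega\rangle^{-1/2}\|f\|_{V^2}.\tag{13}$$

To prove it for large $|\omega|$, cut $J$ into $O(|\omega|)$ periods of $e^{i\omega t}$ and a shorter remainder. Subtract a value of $f$ on each period, and apply Cauchy–Schwarz to the sum of the oscillations. We also recall that $V^2$ is an algebra containing $C^1$.

Let $V_k(t)$ be the Fourier coefficients of $|u|^2-\mu$. Then $V_0=0$ and $\|V_k\|_{C^1}\le C\langle k\rangle^{-d-1}$. For a test function $\phi$, write $z_j=e^{it|j|^2}\hat Z(t,j)$ and $\phi_j=e^{it|j|^2}\hat\phi(t,j)$. By (13),

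$$\Big|\iint(|u|^2-\mu)Z\bar\phi\Big|\le C\sum_{k\ne0}\langle k\rangle^{-d-1}\sum_j\frac{\|z_j\|_{V^2}\|\phi_{j+k}\|_{V^2}}{\langle2k\cdot j+|k|^2\rangle^{1/2}} .$$

For each $k$ we split the inner sum. Where $|2k\cdot j+|k|^2|\le N^{2/5}$ we use Proposition 5.2 iii). Elsewhere the denominator is at least $N^{1/5}$ and we use ii). The total is at most $CN^{-\sigma-1/5}\|\phi\|_{Y^0}$.

For $u^2\bar Z$ the phase is $|j|^2+|k-j|^2\geq|j|^2$. It exceeds $N^{2/5}$ outside the set $\{|e_1\cdot j|\le N^{2/5}\}$, so the same argument applies. Thus

$$\|\mathcal S_1\|_{\mathcal N^0}\le CN^{-\sigma-1/5}.$$

Also $\|\mathcal S_1\|_{\mathcal N^{\sigma+1}}\le C\|Z\|_{L^\infty H^{\sigma+1}}\le CN$. Splitting $\mathcal S_1$ at frequency $N^{1+4\gamma}$, we get

$$\|\mathcal S_1\|_{\mathcal N^\sigma}\le C\big(N^{4\gamma\sigma-1/5}+N^{-4\gamma}\big)\le CN^{-4\gamma},$$

because $4\gamma(\sigma+1)=1/10$. ∎

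### 7.2. The iteration

The error is estimated in two norms. In $H^{\sigma'}$ all the couplings with $Z$ are small, so a poor bound on $U$ is enough. In $H^\sigma$ the flow $U$ is non-expanding up to a lower order term, by (12).

**Proposition 7.2.** *There is $n_0$, depending only on $d$ and $g$, with the following property. Let $n\ge n_0$, and let $\mathsf L\ge1$ bound the norm of $U(t,t')$ on $H^{\sigma'}$ for $0\le t'\le t\le T$. Suppose that $N$ exceeds a constant depending on $d,g,\mathsf B$, and that*

$$\mathsf Ln^2\le N^\gamma .$$

*Then $v$ exists on $[0,T]$ and $\sup_{[0,T]}\|v-u-Z\|_\sigma\le N^{-2\gamma}$.*

*Proof.* Divide $[0,T]$ into at most $Cn$ intervals $J_k=[t_k,t_{k+1}]$ of length at most $h$. Set

$$E_k=\|e\|_{Y^\sigma(J_k)},\quad E_k'=\|e\|_{Y^{\sigma'}(J_k)},\quad a_k=\|e(t_k)\|_\sigma,\quad b_k=\|e(t_k)\|_{\sigma'} .$$

Suppose that $v$ exists up to a time $t_*$. We cut the last interval at $t_*$, and assume that $E_k\le N^{-2\gamma}$ for all $k$. We shall show that then $E_k\le CN^{-3\gamma}$. Since $e$ is smooth, these norms depend continuously on $t_*$. Since a solution bounded in $Y^\sigma$ can be continued, the proposition will follow.

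Put $F=\mathcal S_1+\mathcal S_2+\mathcal R$. By (5), the monomials containing two or three factors $e$ are $O(N^{-4\gamma})$ in $\mathcal N^\sigma$.

In $\mathcal N^{\sigma'}$ we estimate $ZZe$ and $uZe$ by (5), placing one factor $Z$ in $Y^{\sigma'}$, where it is $O(N^{-\nu})$. In $\mathcal N^\sigma$ we use (5) for $ZZe$ and (7) for $uZe$. Together with Lemma 7.1 this gives, on $J_k$,

$$\|F\|_{\mathcal N^{\sigma'}}\le CN^{-4\gamma},\qquad\|F\|_{\mathcal N^\sigma}\le C_0\eta^2E_k+CE_k'+CN^{-4\gamma}.\tag{14}$$

*The lower norm.* We have

$$e(t_k)=\sum_{l<k}U(t_k,t_{l+1})\big[e(t_{l+1})-U(t_{l+1},t_l)e(t_l)\big].$$

So (11) and the first bound in (14) give

$$b_k+E_k'\le C\mathsf LnN^{-4\gamma}.$$

*The critical norm.* The coefficient of $\eta^2E_k$ in (14) and the constant in (11) do not depend on $u$. For $n\ge n_0$ we can therefore absorb this term, and obtain

$$E_k\le C_0a_k+C\mathsf LnN^{-4\gamma}.$$

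By (11), (12) and (14),

$$a_{k+1}\le(1+C_0\eta^2)a_k+C\mathsf LnN^{-4\gamma}.$$

There are at most $Cn=C\eta^{-2}$ steps, and $a_0=0$. Hence $a_k$ and $E_k$ are at most $C\mathsf Ln^2N^{-4\gamma}\le CN^{-3\gamma}$. ∎

# Part 4. The NLS

## 8. The KAM tori are polynomially stable

The tori of [PP] are constructed in the space $\ell^{a,p}$ with weights $e^{a|j|}\langle j\rangle^p$, where $a>0$ is a free parameter and $p>d/2$. (The equation there is the complex conjugate of (1).) Let $\mathtt j_1,\dots,\mathtt j_b$ be the tangential sites.

The KAM theorem of [PP] gives, near each elliptic torus, an analytic symplectic chart $\Psi(\theta,I,z)$ with values in $\ell^{a,p}$. It is defined for $\theta$ in a complex strip of some width $r$, and has two properties.

- In this chart the Hamiltonian is $\omega\cdot I+\sum_j\Omega_j|z_j|^2+P$. The $\Omega_j$ are real. The perturbation $P$ has no terms of degree $\le2$, where $I$ has degree $2$ and $z$ has degree $1$.
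- The chart commutes with the translations of $\mathbb T^d$. The function $e^{i\theta_l}$ has momentum $\mathtt j_l$, and the momentum of $z_j$ differs from $j$ by a bounded amount.

The width $r$ can be fixed independently of small $a$. We consider the tori obtained when $a$ is chosen with $a\max_l|\mathtt j_l|\le r/2$.

**Proposition 8.1.** *The solutions lying on these tori are polynomially stable of order $2$.*

*Proof.* They are bounded in $\ell^{a,p}$, hence in every $H^m$. In the chart the linearized equations are

$$\dot I=0,\qquad\dot z_j=\mp i\Omega_jz_j+\beta_j\cdot I,\qquad\dot\theta=\mathcal AI+\mathrm{Re}\sum_j\beta'_jz_j .$$

The coefficients are evaluated along the torus. The matrix $\mathcal A$ is bounded. The sequences $\beta,\beta'$ both come from the terms of $P$ which are bilinear in $I$ and $z$, and are bounded in $\ell^{a,p}$. So in every $H^\rho$, $\rho\ge0$, the variable $z$ grows at most linearly and $\theta$ at most quadratically.

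It remains to check that $D\Psi(\theta,0,0)$ and its inverse are bounded on $H^\rho$. Write

$$D\Psi(\theta,0,0)=\sum_{k\in\mathbb Z^b}e^{ik\cdot\theta}D_k .$$

By analyticity, $D_k$ has norm at most $Ce^{-r|k|}$ on $\ell^{a,p}$, where $|k|=\sum_l|k_l|$. We give the variables $\theta,I$ the index $0$. By translation invariance, $D_k$ connects two indices $j,j'$ only if

$$|j\pm j'|\le|k|\max_l|\mathtt j_l|+C$$

for one of the two signs. Hence the entries of $D_k$ are $O(\langle k\rangle^pe^{-r|k|/2})$, and each row and column has $O(\langle k\rangle^d)$ non-zero entries. By Schur's test, the norm of $D_k$ on $H^\rho$ is $O(\langle k\rangle^{p+d+\rho}e^{-r|k|/2})$, which is summable in $k$.

The same bound holds for the transposes. Since $D\Psi$ is symplectic, its inverse is bounded as well. ∎

## 9. Final conclusions

### 9.1. Proof of Theorem 1

Since $d\ne4$, we have $\sigma\ne1$. Given $\delta$ and $K$, apply Theorem 3 with $s=\sigma$ and $\Gamma>\max(1,16K/\delta)$. Put $A_i=\|g(i)\|_{\dot H^\sigma}$ for $i=0,1$.

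Fix $n\ge n_0$ so large that $\eta A_0\le\delta/8$ and $\|W(T)\|_\sigma\ge\eta A_1/2$ for all large $N$. This is possible by (9) and Proposition 5.2 i). Note that $n$, and hence $T$, is chosen independently of the background. Choose an integer $M$ with

$$\delta^2/32\le M\eta^2A_0^2\le\delta^2/16 .$$

Let $u$ be a solution on $[0,\infty)$. By (F3) there is a smooth solution $u^0$ on $[0,T]$ with $\|u^0(0)-u(0)\|_\sigma<\delta/2$. We now add $M$ waves, one after the other, treating the previous ones as part of the background.

Suppose that a smooth solution $u^l$ on $[0,T]$ has been constructed. Its constants $\mathsf B$ and $\mathsf L$ are finite, so Proposition 7.2 applies for all large $N$. It gives a smooth solution $u^{l+1}$ on $[0,T]$ with

$$u^{l+1}(0)=u^l(0)+W(0),\qquad u^{l+1}(T)=u^l(T)+Z(T)+o(1)\quad\text{in }H^\sigma$$

as $N\to\infty$. By Proposition 5.2 ii), $W(0)$ and $Z(T)$ are bounded in $H^\sigma$ and tend to zero in $L^2$. Hence they tend weakly to zero in $H^\sigma$, and we can fix $N$ so that

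$$\|u^{l+1}(0)-u^0(0)\|_\sigma^2\le\|u^l(0)-u^0(0)\|_\sigma^2+2\eta^2A_0^2,$$

$$\|u^{l+1}(T)\|_\sigma^2\ge\|u^l(T)\|_\sigma^2+\tfrac18\eta^2A_1^2 .$$

After $M$ steps, $v=u^M$ satisfies

$$\|v(0)-u^0(0)\|_\sigma^2\le\delta^2/8,\qquad\|v(T)\|_\sigma^2\ge\Gamma^2\delta^2/256>K^2 .$$

Thus $u$ is strongly unstable.

Finally, let $\mathcal B_K$ be the set of data whose solution is defined on $[0,\infty)$ and bounded by $K$ in $H^\sigma$. Let $\mathcal O_K$ be the set of data whose solution has norm larger than $K$ at some positive time. The two sets are disjoint, and $\mathcal O_K$ is open by (F3). We have just shown that every point of $\mathcal B_K$ is a limit of points of $\mathcal O_K$. So $\mathcal B_K$ is contained in the boundary of an open set, and is nowhere dense. The union of the $\mathcal B_K$ over $K\in\mathbb N$ is meagre. ∎

### 9.2. Proof of Theorem 2

In the stated range we have $s\ne1$, $s<\sigma+\frac12$ and $2(s-\sigma)(\alpha+2)<\gamma$. Given $\delta$ and $K$, apply Theorem 3 with this $s$ and with $\Gamma>1$ so large that

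$$\Gamma\delta/2>K+\sup_t\|u(t)\|_s .$$

Put $A_i=\|g(i)\|_{\dot H^s}$. For large $N$ choose

$$n=\big\lceil4A_0^2\,\delta^{-2}N^{2(s-\sigma)}\big\rceil .$$

Then $\eta\to0$ and $\eta N^{s-\sigma}A_0\to\delta/2$. By (9), $\|W(0)\|_s\to\delta/2$.

By polynomial stability, $\mathsf B$ does not depend on $T$ and $\mathsf L=O(n^\alpha)$. Hence $\mathsf Ln^2\le N^\gamma$ for large $N$, and Proposition 7.2 provides the solution $v$ on $[0,T]$.

By Proposition 5.2 and (8), the difference $W(T)-\eta S_Ng(1)$ is $o(\eta)$ in $H^\sigma$ and $O(\eta N)$ in $H^{\sigma+1}$. By interpolation it is $o(1)$ in $H^s$. Therefore

$$\|Z(T)\|_s\to\frac{\delta A_1}{2A_0}\ge\frac{\Gamma\delta}2 .$$

Let $P$ be the projection on the frequencies $|j|\le N^2$. Then

$$\|(1-P)Z(T)\|_s\le CN^{2(s-\sigma)-1}\to0,\qquad\|Pe(T)\|_s\le CN^{2(s-\sigma)-2\gamma}\to0 .$$

It follows that

$$\liminf_{N\to\infty}\|v(T)\|_s\ge\liminf_{N\to\infty}\|Pv(T)\|_s\ge\frac{\Gamma\delta}2-\sup_t\|u(t)\|_s>K .$$

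So $u$ is strongly unstable in $H^s$. The statement on the tori of [PP] follows from Proposition 8.1. ∎
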